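\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\p{\partial}
\def\calM{\mathcal{M}}
\def\calN{\mathcal{N}}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title[Uniqueness of Type I blow-up limits]{Uniqueness of Type I blow-up limits for supercritical heat flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Type I singularities of the equation $u_t=\Delta u+u^p$ and of the harmonic map heat flow, without symmetry assumptions. In the supercritical range the self-similar profiles are not classified, so the limit of the rescaled solution might depend on the sequence of times. We prove that it does not, as soon as one limit decays at infinity. For positive solutions of the first equation this yields a nonradial form of a dichotomy of Matano and Merle, and uniqueness at every incomplete Type I blow-up in dimension three. For the harmonic map flow from a three-manifold into an analytic target it yields uniqueness at every Type I singularity. The proof combines a trapping argument with the {\L}ojasiewicz-Simon inequality for a corrected Gaussian energy.
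\end{abstract}

\maketitle

\section{Introduction}

When a solution of a parabolic equation blows up at the self-similar rate, a monotonicity formula often shows that its rescalings converge to self-similar solutions along subsequences. Whether different subsequences give the same limit is one of the basic questions about such singularities.

For the equation $u_t=\Delta u+|u|^{p-1}u$ in $n$ dimensions, Giga and Kohn \cite{GK85} answered it for $(n-2)p\le n+2$ by showing that all bounded profiles are constant. This classification fails for larger $p$. In three dimensions, for instance, there are infinitely many nonconstant profiles for every $p>5$, see \cite{Troy,Lepin,BQ}. Matano and Merle \cite{MM} proved uniqueness of the limit for radial solutions. They also showed that $|x|^{2/(p-1)}u(x,T)$ has a finite or infinite limit at the origin, and that this limit identifies the kind of blow-up. Their argument counts intersections, and is therefore restricted to one variable. Without symmetry, there is an energy gap above the constant profile \cite{WWW}, and solutions converging to certain nonconstant profiles have been constructed under spectral conditions \cite{CRS,MRS}. We are not aware of a uniqueness theorem for nonconstant profiles which assumes neither symmetry nor information on the spectrum.

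The same question arises for the harmonic map heat flow, from Struwe's monotonicity formula \cite{Struwe}. Three is the lowest dimension in which Type I singularities occur. Profiles were found by Fan \cite{Fan}, and one of them is stable among corotational maps \cite{BDS,BD}. The set of all profiles is again unknown.

Our use of a {\L}ojasiewicz inequality is prompted by the work of Burq, Raugel and Schlag \cite{BRS} on weakly damped Klein-Gordon equations. They find one equilibrium in the $\omega$-limit set, and prove a trapping lemma which turns closeness in $L^2$ into closeness in a strong norm. They then apply the {\L}ojasiewicz-Simon inequality \cite{Loj,Simon} to the energy plus a time-dependent correction, for as long as the trajectory remains trapped. Our proof has three analogous steps, in similarity variables.

We consider classical solutions on $M\times(0,T)$ of two equations. The first is
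\begin{equation}\tag{F}\label{F}
u_t=\Delta u+|u|^{p-1}u,
\end{equation}
where $M\subset\R^n$ is open and $p>1$. The second is
\begin{equation}\tag{HM}\label{HM}
u_t=(\Delta_M u)^\top,\qquad u(x,t)\in N,
\end{equation}
where $M$ is a smooth Riemannian $n$-manifold without boundary, $N\subset\R^m$ is a compact real analytic submanifold, and $\top$ is the projection onto $T_uN$. We set
\[
\begin{array}{llll}
\sigma=\frac2{p-1}, & \beta=\sigma, & z_u=u^2 &\text{ for \eqref{F}},\\[2pt]
\sigma=0, & \beta=1, & z_u=|\nabla u|^2 &\text{ for \eqref{HM}}.
\end{array}
\]
A point $x_0\in M$ is a \emph{blow-up point} if $z_u$ is unbounded in every neighborhood of $(x_0,T)$. We assume that the blow-up is of Type I:
\begin{equation}\tag{H.1}\label{H1}
z_u(x,t)\le K(T-t)^{-\beta}\quad\text{near }(x_0,T).
\end{equation}
For \eqref{F} we also assume that
\begin{equation}\tag{H.2}\label{H2}
u\ge0,\quad\text{or }p\text{ is an odd integer}.
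\end{equation}
In normal coordinates at $x_0$, let
\[
w(y,s)=(T-t)^{\sigma/2}\,u\big(x_0+y\sqrt{T-t},\,t\big),\qquad s=-\log(T-t).
\]
A \emph{blow-up limit} is a limit $W$ of $w(\cdot,s_k)$ in $C^2_{loc}(\R^n)$, for some sequence $s_k\to\infty$. We call $W$ \emph{decaying} if $z_W(y)\to0$ as $|y|\to\infty$.

Our first two theorems concern \eqref{F}.

\begin{theorem}\label{Th1}
Let $u\ge0$ solve \eqref{F}, and let $x_0$ be a blow-up point at which \eqref{H1} holds. Put $u(x,T)=\liminf_{t\to T}u(x,t)$. Then
\begin{enumerate}
\item either $\ \sup_{|x-x_0|=r}r^\sigma u(x,T)\to\infty$ as $r\to0$,
\item or $x_0$ is an isolated blow-up point, $w(s)$ converges to a single nonconstant profile as $s\to\infty$, and $r^\sigma u(x_0+r\omega,T)$ converges in $C^1(S^{n-1})$ to a positive function of $\omega$ as $r\to0$.
\end{enumerate}
\end{theorem}

We say that the blow-up is \emph{incomplete} at $x_0$ if $u$ extends to a nonnegative distributional solution of \eqref{F} which is of class $L^p$ in a full space-time neighborhood of $(x_0,T)$. The threshold solutions of Ni, Sacks and Tavantzis \cite{NST} have this property. For supercritical $p$ and convex domains they do blow up in finite time \cite{CDZ}.

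\begin{theorem}\label{Th2}
In the setting of Theorem~\ref{Th1}, suppose that the blow-up is incomplete at $x_0$ and that $(n-3)p\le n+1$. Then the second alternative holds. In dimension three this applies to every $p$.
\end{theorem}

For the harmonic map flow in dimension three, the Type I bound suffices.

\begin{theorem}\label{Th3}
Let $u$ solve \eqref{HM} on a closed three-manifold, and suppose that $|\nabla u|^2\le K(T-t)^{-1}$. Then there are finitely many blow-up points. At each of them $w(s)$ converges to a single nonconstant profile, and $u(x_0+r\omega,T)$ has a limit in $C^1(S^2)$ as $r\to0$.
\end{theorem}

All three statements rest on the next one, which holds in every dimension.

\begin{theorem}\label{Th4}
Let $u$ solve \eqref{HM}, or \eqref{F} with \eqref{H2}, and let $x_0$ be a blow-up point at which \eqref{H1} holds. Suppose that one blow-up limit $W$ is decaying. Then $z_W\not\equiv0$, $w(s)\to W$ in $C^2_{loc}$, and there is $\nu>0$ such that
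\[
\|w(s)-W\|_{L^2(B_R)}\le C_R\,s^{-\nu}\quad\text{for all }R\text{ and all large }s .
\]
Moreover $x_0$ is an isolated blow-up point, and in $C^1(S^{n-1})$
\[
\lim_{r\to0}r^\sigma u(x_0+r\omega,T)=\Phi(\omega):=\lim_{r\to\infty}r^\sigma W(r\omega).
\]
For nonnegative solutions of \eqref{F} one has $\Phi>0$.
\end{theorem}

No nondegeneracy or isolatedness of $W$ is assumed. On the other hand, we do not settle the uniqueness problem for all singularities. We say nothing about Type II blow-up, nor about uniqueness under the first alternative of Theorem~\ref{Th1}, which includes cylindrical profiles.

The closest earlier work is the theorem of Chodosh and Schulze \cite{CS} on asymptotically conical tangent flows of the mean curvature flow, which followed the compact and cylindrical cases \cite{Schulze,CM}. From \cite{CS} we take the idea of proving the {\L}ojasiewicz inequality in a space adapted to the cone, and of applying it on a ball which expands exponentially in time. Adding the tail of an error term to the energy is a device from \cite{HT,CJ}.

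The paper is arranged as follows. Section~2 introduces the Gaussian energy and a local regularity criterion. Section~3 contains the trapping lemma, and Theorem~\ref{Th4} is proved in Section~4. In Sections~5 and~6 we produce a decaying limit under the hypotheses of Theorems~\ref{Th1}--\ref{Th3}. The {\L}ojasiewicz-Simon inequality is proved in Appendix~A.

\section{Basic properties}

\subsection{Similarity variables and the energy}

From now on $x_0=0$ is a blow-up point, $T=0$, and \eqref{H1} holds for $|x|\le3r_0$ and small $-t>0$. We write $\jp y=(1+|y|^2)^{1/2}$ and $\rho=e^{-|y|^2/4}$. The norm and scalar product of $L^2(\rho\,dy)$ are $\|\cdot\|$ and $(\cdot,\cdot)$, and $H^1_\rho$ is the corresponding Sobolev space.

We first remove the constraint from \eqref{HM}, by a device of Hamilton \cite{Ham}. Let $\pi$ be the nearest point projection onto $N$. The map $\iota=2\pi-\mathrm{id}$ is an analytic involution of a tubular neighborhood of $N$, with fixed point set $N$. Let $\gamma$ be the average of the Euclidean metric and its pull-back by $\iota$. Then $\gamma$ is analytic and is Euclidean at the points of $N$. Since $\iota$ is an isometry of $\gamma$, $N$ is totally geodesic. Thus $u$ also solves the harmonic map flow into this neighborhood, with the metric $\gamma$. Let $\Gamma$ denote the Christoffel symbols of $\gamma$. For \eqref{F} we let $\gamma$ be the standard metric of $\R$.

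Define
\[
L=-\Delta+\tfrac12y\cdot\nabla+\tfrac\sigma2,\qquad \calM(v)=-Lv+\calN(v),
\]
where, for \eqref{F},
\[
\calN(v)=|v|^{p-1}v,\qquad E(v)=\int\Big(\frac{|\nabla v|^2}2+\frac\sigma4v^2-\frac{|v|^{p+1}}{p+1}\Big)\rho\,dy,
\]
and, for \eqref{HM},
\[
\calN(v)=\sum_i\Gamma(v)(\p_iv,\p_iv),\qquad E(v)=\frac12\int\sum_i\gamma_v(\p_iv,\p_iv)\,\rho\,dy .
\]
In both cases integration by parts gives
\begin{equation}\label{grad}
E'(v)\varphi=-\int\gamma_v(\calM(v),\varphi)\,\rho\,dy .
\end{equation}
A \emph{profile} is a bounded solution of $\calM(W)=0$ with bounded gradient. It generates the self-similar solution $U(x,t)=(-t)^{-\sigma/2}W(x/\sqrt{-t})$ on $\R^n\times(-\infty,0)$.

Put $u_\lambda(x,t)=\lambda^\sigma u(\lambda x,\lambda^2t)$, so that $w(s)=u_\lambda(\cdot,-1)$ with $\lambda=e^{-s/2}$. By \eqref{H1} and interior parabolic estimates, $u_\lambda$ is bounded in a parabolic $C^{2,\alpha}$ norm for $|x|\le 2r_0/\lambda$ and $t$ in any compact subset of $(-\infty,0)$, uniformly for small $\lambda$.

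To make $w$ globally defined, we replace $u(x,t)$ by $u(\phi(x),t)$. Here $\phi:\R^n\to B_{2r_0}$ is smooth with bounded derivatives, and is the identity on $B_{r_0}$. This does not affect any of our statements. Now $w(s)$ is bounded in $C^{2,\alpha}(\R^n)$ for large $s$, and
\begin{equation}\label{eqw}
w_s=\calM(w)+h,\qquad |h(y,s)|\le Ce^{-s}\jp y^2 .
\end{equation}
Indeed, for $|y|\le r_0e^{s/2}$ the error $h$ comes only from the metric of $M$, which is $\delta_{ij}+O(|x|^2)$ with derivatives $O(|x|)$. For $|y|\ge r_0e^{s/2}$ it is enough that $h$ is bounded.

Since $\gamma$ is Euclidean along $w$, \eqref{grad} and \eqref{eqw} imply
\begin{equation}\label{dE}
\frac d{ds}E(w(s))\le-\frac12\|\calM(w)\|^2+\frac12\|h\|^2,\qquad \|h(s)\|\le C_0e^{-s}.
\end{equation}

\begin{lemma}\label{lem:limit}
The energy $E(w(s))$ has a limit $E_\infty$. Every sequence $\lambda_k\to0$ has a subsequence along which $u_{\lambda_k}$ converges, in $C^{2,1}_{loc}(\R^n\times(-\infty,0))$, to the self-similar solution $U$ generated by a profile $W$ with $E(W)=E_\infty$. In particular, if $s_k\to\infty$ and $\|w(s_k)-W\|\to0$, then the whole sequence $u_{\lambda_k}$, $\lambda_k=e^{-s_k/2}$, converges to $U$.
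\end{lemma}

\begin{proof}
The energy is bounded. By \eqref{dE} it converges, and $\|w_s\|$ is square integrable at infinity. Hence every limit of $w(\cdot,s_k+\cdot)$ is independent of $s$. Such limits exist by the $C^{2,\alpha}$ bound, and they solve $\calM(W)=0$ by \eqref{eqw}. The energy passes to the limit by dominated convergence.
\end{proof}

The same proof, with $h=0$, applies to a solution $V$ on $\R^n\times(-\infty,0)$ with $z_V\le K(-t)^{-\beta}$ and to a sequence $\lambda_k\to\infty$. A subsequence of $V_{\lambda_k}$ then converges to a self-similar solution.

\subsection{A local regularity criterion}

After increasing $K$, the function $z=z_u$ satisfies near the origin
\begin{equation}\label{sub}
z_t\le \mathcal Az+K(1+z^{1/\beta})z,\qquad 0\le z\le K(-t)^{-\beta},
\end{equation}
where $\mathcal A=a^{ij}\p_{ij}+b^i\p_i$ is the Laplacian of $M$ and $|a|,|b|\le K$. For \eqref{F} this is a direct computation, and for \eqref{HM} it is the Bochner inequality \cite{ES}. These properties are preserved by spatial translations and by the rescalings with $\lambda\le1$. For solutions on $\R^n$ they are preserved by all rescalings.

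The next lemma is a form of the nondegeneracy theorem of \cite{GK89} and of the small energy regularity of \cite{Struwe}. We include a proof which covers both equations.

\begin{lemma}\label{lem:reg}
There exist $R_*>1$ and $\eps_*>0$, depending on $n,K,\beta$, with the following property. If \eqref{sub} holds in $B_{R_*}\times[-1,0)$ and $z(\cdot,-1)\le\eps_*$ in $B_{R_*}$, then $z\le1$ in $B_1\times[-1,0)$.
\end{lemma}

\begin{proof}
We start from a linear estimate. Suppose that $0\le z\le m'$ and $z_t\le\mathcal Az+qz$ in $\overline B(x,\ell)\times[t',t'+\tau]$, with constants $q\ge0$ and $\tau\le1$, and that $z(\cdot,t')\le m$. By the maximum principle, $e^{-q(t-t')}z(x',t)$ lies below the supersolution
\[
m+2m'e^{-\ell/\sqrt{n\tau}}\,e^{C(t-t')/\tau}\sum_i\cosh\frac{x_i'-x_i}{\sqrt\tau}.
\]
Therefore
\begin{equation}\label{lin}
z(x,t)\le e^{q\tau}\big(m+Cm'e^{-\ell/\sqrt{n\tau}}\big),\qquad t'\le t\le t'+\tau .
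\end{equation}

Let $D$ be large. Set $t_j=-4^{-j}$ and $\ell_j=D2^{-j/2}$ for $j\ge0$, and
\[
R_j=1+2\sum_{i\ge j}\ell_i,\qquad R_*=R_0,\qquad m_j=\sup_{B_{R_j}}z(\cdot,t_j).
\]
On $[t_j,t_{j+1}]$, \eqref{sub} allows us to take $m'=K4^{(j+1)\beta}$ and $q=C4^j$ in \eqref{lin}. This gives
\begin{equation}\label{step1}
z\le C_1(m_j+\delta_j)\quad\text{in }B_{R_j-\ell_j}\times[t_j,t_{j+1}],
\end{equation}
where $\delta_j=C4^{j\beta}\exp(-D2^{j/2}/\sqrt n)$ and $C$ is large. If the right-hand side of \eqref{step1} is at most $1$, we may apply \eqref{lin} again in the smaller ball, now with $m'=1$ and $q=2K$. We obtain
\[
m_{j+1}\le e^{2K4^{-j}}(m_j+\delta_j).
\]
Choose $\eps_*$ small and $D$ large, so that $C_1e^{3K}(\eps_*+\sum_i\delta_i)\le1$. By induction, $m_j+\delta_j\le e^{3K}(\eps_*+\sum_i\delta_i)$ for all $j$. The lemma now follows from \eqref{step1}.
\end{proof}

\begin{coro}\label{cor:nontriv}
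No blow-up limit satisfies $z_W\equiv0$.
\end{coro}

\begin{proof}
Otherwise Lemma~\ref{lem:reg} applies to $u_{\lambda_k}$ for large $k$, and $z_u$ is bounded near the origin.
\end{proof}

\section{Trapping the trajectory near a decaying profile}

Let $W$ be a decaying blow-up limit and $U$ the associated self-similar solution. We denote by $X$ the Banach space of $C^1$ functions on $\R^n$ with finite norm
\[
\|v\|_X=\sup_y\,[v](y),\qquad [v](y)=\jp y^\sigma|v(y)|+\jp y^{\sigma+1}|\nabla v(y)| .
\]
The natural distance between $u$ and $U$ is measured on the parabolic hemisphere $\Sigma=\{(x,t): t<0,\ |x|^2-t=1\}$. Put
\[
\delta(s)=\sup_\Sigma\big(|u_\lambda-U|+|\nabla(u_\lambda-U)|\big),\qquad\lambda=e^{-s/2}.
\]
The point $(y/\jp y,-\jp y^{-2})$ belongs to $\Sigma$. At this point $U$ equals $\jp y^\sigma W(y)$, and $u_{\lambda\jp y}$ equals $\jp y^\sigma w(y,s)$. Treating the gradients in the same way, we find
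\begin{equation}\label{transport}
\|W\|_X=\sup_\Sigma(|U|+|\nabla U|),\qquad [w(s)-W](y)\le\delta(s-2\log\jp y).
\end{equation}
Thus the far field at time $s$ is controlled by $\delta$ at earlier times.

\begin{lemma}\label{lem:trap}
The functions $U$ and $\nabla U$ extend continuously to $\{t=0,\ x\ne0\}$, and $W\in X$. For every $\eps>0$ there exist $\eps'>0$ and $s_*$ such that
\begin{equation}\label{trap}
s\ge s_*\ \text{ and }\ \|w(s)-W\|\le\eps'\quad\Longrightarrow\quad\delta(s)\le\eps .
\end{equation}
\end{lemma}

\begin{proof}
Let $s_k\to\infty$ be any sequence with $\|w(s_k)-W\|\to0$, and put $u^k=u_{\lambda_k}$ with $\lambda_k=e^{-s_k/2}$. Such sequences exist. By Lemma~\ref{lem:limit}, $u^k\to U$ in $C^{2,1}_{loc}$ for $t<0$.

Fix $x\neq0$. Since $W$ is decaying, there is $\mu\in(0,1)$ such that $z_W\le\eps_*/2$ in $\overline B(x/\mu,R_*)$. For large $k$ it follows that
\[
z_{u^k}(\cdot,-\mu^2)\le\eps_*\mu^{-2\beta}\quad\text{in }B(x,R_*\mu).
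\]
Lemma~\ref{lem:reg}, translated and rescaled, gives $z_{u^k}\le\mu^{-2\beta}$ in $B(x,\mu)\times[-\mu^2,0)$. Hence $u^k$ and the nonlinear term in its equation are bounded there, uniformly in $k$. By interior estimates, $u^k$ and $\nabla u^k$ are uniformly bounded and uniformly H\"older continuous in $B(x,\mu/2)\times[-\mu^2/2,0)$.

This proves the extension property of $U$, and $W\in X$ follows from \eqref{transport}. Since $\overline\Sigma$ is compact and does not contain the origin, it also proves that $\delta(s_k)\to0$. As the sequence $s_k$ was arbitrary, \eqref{trap} follows.
\end{proof}

\section{Proof of Theorem~\ref{Th4}}

\subsection{The inequality on large balls}

Theorem~\ref{th:Loja} in the appendix provides $\eps_0>0$ and $\theta\in(0,\frac12)$ such that
\begin{equation}\label{LS}
|E(v)-E(W)|^{1-\theta}\le C\|\calM(v)\|\quad\text{if }\|v-W\|_X\le\eps_0 .
\end{equation}
This cannot be applied to $w(s)$ directly, because $u$ may have other singularities, which make $w(s)$ large far away. We need a local version.

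\begin{lemma}\label{lem:locLS}
There exist $\eps_1,C_2>0$ such that, for large $s$ and any $R\ge1$, the condition $[w(s)-W]\le\eps_1$ in $B_{2R}$ implies
\[
|E(w(s))-E(W)|^{1-\theta}\le C_2\big(\|\calM(w(s))\|+R^{-2}\big).
\]
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(B_2)$ equal $1$ in $B_1$, with $0\le\chi\le1$, and put
\[
v=W+\chi(\cdot/R)\,(w(s)-W).
\]
Then $\|v-W\|_X\le C\eps_1\le\eps_0$ for small $\eps_1$. The functions $v$ and $w(s)$ agree in $B_R$ and are bounded in $C^2(\R^n)$. Because of the Gaussian weight,
\[
|E(v)-E(w(s))|+\|\calM(v)-\calM(w(s))\|\le CR^{-4}.
\]
Now apply \eqref{LS} to $v$, and note that $R^{-4(1-\theta)}\le R^{-2}$.
\end{proof}

\subsection{The corrected energy $H$}

Let $\eta\in(0,1)$ and $s_0$ be parameters, with $s_0$ large and $C_0e^{-s_0}\le\eta$. For $s\ge s_0$ define
\[
R(s)=\eta^{-1/2}e^{(s-s_0)/2},\qquad H(s)=E(w(s))-E(W)+R(s)^{-4},
\]
and put $b(s)=\|\calM(w(s))\|+R(s)^{-2}$.

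\begin{lemma}\label{lem:H}
The function $H$ is positive and decreasing, and $\|w_s\|\le b$. There is $c>0$, independent of $\eta$ and $s_0$, such that
\begin{equation}\label{Hineq}
-(H^\theta)'\ge c\,b,\qquad -H'\ge c\,H^{2-2\theta}
\end{equation}
at every time $s$ for which $[w(s)-W]\le\eps_1$ in $B_{2R(s)}$.
\end{lemma}

\begin{proof}
We have $\|h\|\le C_0e^{-s}\le R^{-2}$, so $\|w_s\|\le b$ by \eqref{eqw}. By \eqref{dE},
\[
H'\le-\tfrac12\|\calM(w)\|^2+\tfrac12R^{-4}-2R^{-4}\le-\tfrac14b^2<0 .
\]
Since $E(W)=E_\infty$, the function $H$ tends to $0$, and is therefore positive. Under the stated condition, Lemma~\ref{lem:locLS} gives $H^{1-\theta}\le(C_2+1)b$. Together with $-H'\ge b^2/4$, this yields \eqref{Hineq}.
\end{proof}

\subsection{Conclusion of the proof}

Let $\eps'$ and $s_*$ be given by Lemma~\ref{lem:trap} for $\eps=\eps_1$. Choose $\eta$ so that $c^{-1}(2\eta^2)^\theta\le\eps'/4$, and let $\Lambda=\log(9/\eta)$.

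There is a sequence $s_k\to\infty$ with $w(s_k)\to W$. By Lemma~\ref{lem:limit}, $w(s_k+\tau)\to W$ in $L^2_\rho$, uniformly for bounded $\tau$. We may thus take $s_0=s_k$ so large that $C_0e^{-s_0}\le\eta$, $s_0-\Lambda\ge s_*$, and
\[
E(w(s_0))-E(W)\le\eta^2,\qquad \|w(s)-W\|\le\eps'/4\ \text{ for }s\in[s_0-\Lambda,s_0].
\]
In particular $H(s_0)\le2\eta^2$. Let $[s_0,s_1)$ be the maximal interval on which $\|w(s)-W\|<\eps'$.

If $s\in[s_0,s_1)$ and $|y|\le2R(s)$, then $\jp y\le3R(s)$, and so
\[
s-2\log\jp y\in[s_0-\Lambda,s].
\]
By \eqref{trap} and \eqref{transport} we get $[w(s)-W]\le\eps_1$ in $B_{2R(s)}$. Hence \eqref{Hineq} holds throughout $[s_0,s_1)$, and
\[
\int_{s_0}^{s_1}\|w_s\|\,ds\le c^{-1}H(s_0)^\theta\le\eps'/4 .
\]
It follows that $\|w(s)-W\|\le\eps'/2$ on this interval, which forces $s_1=\infty$.

The trajectory therefore has finite length in $L^2_\rho$, and its limit must be $W$. The second inequality in \eqref{Hineq} gives $H(s)\le Cs^{-1/(1-2\theta)}$. The first then gives
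\[
\|w(s)-W\|\le c^{-1}H(s)^\theta\le Cs^{-\nu},\qquad\nu=\frac\theta{1-2\theta}.
\]
Convergence in $C^2_{loc}$ follows from the $C^{2,\alpha}$ bound, and $z_W\not\equiv0$ by Corollary~\ref{cor:nontriv}.

By Lemma~\ref{lem:trap} we now have $\delta(s)\to0$. The parabolic dilates of $\Sigma$ by small factors fill a punctured backward neighborhood of the origin. In that neighborhood, therefore,
\[
|u|\le C(|x|^2-t)^{-\sigma/2},\qquad|\nabla u|\le C(|x|^2-t)^{-(\sigma+1)/2}.
\]
So the origin is an isolated blow-up point, and $u$, $\nabla u$ extend continuously to $t=0$ for small $x\ne0$. Letting $t\to0$ in the definition of $\delta$, we see that $u_\lambda(\cdot,0)\to U(\cdot,0)$ in $C^1(S^{n-1})$ as $\lambda\to0$. Finally, $r^\sigma W(r\omega)=U(\omega,-r^{-2})$ converges in $C^1(S^{n-1})$ to $U(\omega,0)=\Phi(\omega)$. For nonnegative solutions of \eqref{F}, the positivity of $\Phi$ follows from \eqref{lower} below. \qed

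\section{Proof of Theorem~\ref{Th1}}

The two alternatives exclude each other. Suppose that the first one fails. Then there are $\lambda_k\to0$ and $C_3$ such that $u^k=u_{\lambda_k}$ satisfies
\[
\liminf_{t\to0}u^k(x,t)\le C_3\quad\text{for }|x|=1 .
\]
Passing to a subsequence, we may assume that $u^k\to U$, with a profile $W\ge0$. By Theorem~\ref{Th4} it is enough to show that $W$ is decaying.

Fix $a>0$. Since $\nabla W$ is bounded, there is $\ell=\ell(a)\in(0,1]$ such that $W(y)\ge4a$ implies $W\ge2a$ in $\overline B(y,\ell)$. Let $y$ be such a point with $|y|\ge1$, and set $\mu=1/|y|$ and $x=\mu y$. For large $k$,
\[
u^k(\cdot,-\mu^2)\ge a\mu^{-\sigma}\quad\text{in }B(x,\ell\mu).
\]
Let $\psi_1$ be the first Dirichlet eigenfunction of the unit ball, normalized by $\psi_1(0)=\max\psi_1=1$, and let $\Lambda_1$ be its eigenvalue. As $u^k$ is a nonnegative supersolution of the heat equation,
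\[
u^k(x',t)\ge a\mu^{-\sigma}\,\psi_1\Big(\frac{x'-x}{\ell\mu}\Big)\exp\Big(-\Lambda_1\frac{t+\mu^2}{\ell^2\mu^2}\Big)
\]
in $B(x,\ell\mu)\times[-\mu^2,0)$. Taking $x'=x$ and $t\to0$, we obtain $a|y|^\sigma e^{-\Lambda_1/\ell^2}\le C_3$. Hence the set $\{W\ge4a\}$ is bounded for every $a>0$. \qed

\section{Proofs of Theorems~\ref{Th2} and~\ref{Th3}}

\subsection{Dimension reduction}

We use the classical splitting argument.

\begin{lemma}\label{lem:split}
Let $W$ be a blow-up limit which is not decaying. Then there is a profile $W_1$ with $z_{W_1}\not\equiv0$ which is constant in one direction. Its self-similar solution $U_1$ is a locally uniform limit of rescaled spatial translates of $U$.
\end{lemma}

\begin{proof}
Choose $y_k$ such that $|y_k|\to\infty$, $y_k/|y_k|\to e$ and $z_W(y_k)\ge a>0$. Along a subsequence, $U(\cdot+y_k,\cdot)$ converges in $C^{2,1}_{loc}$ to a solution $V$ on $\R^n\times(-\infty,0)$, with
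\[
z_V\le K(-t)^{-\beta},\qquad z_V(0,-1)\ge a .
\]
Self-similarity of $U$ means that $x\cdot\nabla U+2tU_t+\sigma U=0$. We evaluate this identity at $(x+y_k,t)$, divide by $|y_k|$ and pass to the limit. This gives $e\cdot\nabla V=0$.

By the remark after Lemma~\ref{lem:limit}, there are $\lambda_j\to\infty$ such that $V_{\lambda_j}$ converges to a self-similar solution $U_1$. Its profile $W_1$ is constant in the direction $e$. If $z_{W_1}\equiv0$, then Lemma~\ref{lem:reg} applies to $V_{\lambda_j}$ for large $j$, and
\[
\lambda_j^{2\beta}z_V(0,-1)=z_{V_{\lambda_j}}(0,-\lambda_j^{-2})\le1 .
\]
This contradicts $z_V(0,-1)\ge a$.
\end{proof}

\subsection{Incomplete blow-up}

\begin{proof}[Proof of Theorem~\ref{Th2}]
Let $\hat u$ be the extension of $u$, and write $Q_r(a)=B(a,r)\times(-r^2,r^2)$. For small $|a|$ and $r$, take a standard cutoff $\psi$ which equals $1$ on $Q_r(a)$ and is supported in $Q_{2r}(a)$. Fix an integer $j\ge2p/(p-1)$. As in \cite{BP}, testing the equation with $\psi^j$ and using H\"older's inequality gives
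\[
\iint\hat u^p\psi^j\le\frac C{r^2}\iint\hat u\,\psi^{j-2}\le Cr^{(n+2)\frac{p-1}p-2}\Big(\iint\hat u^p\psi^j\Big)^{1/p}.
\]
Consequently
\begin{equation}\label{morrey}
\int_{-r^2}^0\int_{B(a,r)}u^p\,dx\,dt\le Cr^{n-\sigma}.
\end{equation}
This estimate is invariant under rescaling and spatial translation. By Fatou's lemma it holds, for all $a$ and $r$, for the self-similar solution $U$ of any blow-up limit $W$.

Suppose that $W$ is not decaying. Then \eqref{morrey} also holds for the solution $U_1$ of Lemma~\ref{lem:split}, and $W_1$ is a nonzero, nonnegative, bounded profile in $n-1$ variables. The Liouville theorem of Giga and Kohn \cite{GK85} states that the only bounded profiles in $d$ variables, when $(d-2)p\le d+2$, are $0$ and $\pm\kappa$ with $\kappa=(p-1)^{-1/(p-1)}$. Our assumption is this condition for $d=n-1$. Thus $U_1=\kappa(-t)^{-1/(p-1)}$. But then $U_1^p$ is not integrable up to $t=0$, contrary to \eqref{morrey}.

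Hence $W$ is decaying, and Theorem~\ref{Th4} applies.
\end{proof}

\subsection{The harmonic map flow in dimension three}

\begin{proof}[Proof of Theorem~\ref{Th3}]
Suppose that a blow-up limit is not decaying. Lemma~\ref{lem:split} gives a nonconstant profile $W_1:\R^2\to N$ with bounded gradient. The vector $LW_1$ is normal to $N$, whereas $y\cdot\nabla W_1$ is tangent. Integrating by parts in $\R^2$, we get
\[
0=(LW_1,\,y\cdot\nabla W_1)=\int\Big(|\nabla W_1|^2+\frac y2\cdot\nabla|\nabla W_1|^2\Big)\rho\,dy=\int\frac{|y|^2}4|\nabla W_1|^2\rho\,dy .
\]
So $W_1$ is constant, a contradiction. Theorem~\ref{Th4} therefore applies at every blow-up point. The set of these points is closed and discrete in a compact manifold, hence finite.
\end{proof}

\appendix
\section{The {\L}ojasiewicz-Simon inequality}

\begin{theorem}\label{th:Loja}
Let $W\in X$ be a profile. For \eqref{F}, assume that $p$ is odd, or that $W\ge0$ and $W\not\equiv0$. Then there exist $\eps_0,C>0$ and $\theta\in(0,\frac12)$ such that \eqref{LS} holds for every $v\in C^2(\R^n)$ with $\|v-W\|_X\le\eps_0$ and $\calM(v)\in L^2_\rho$.
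\end{theorem}

These hypotheses hold in Section~4, by Lemma~\ref{lem:trap}, \eqref{H2} and Corollary~\ref{cor:nontriv}. The proof is a Lyapunov-Schmidt reduction, as in \cite{Simon,CS}. The energy is in general not analytic on $H^1_\rho$. We therefore construct the reduction in $X$, and estimate the distance to it in $H^1_\rho$.

Let $Y$ be the space of measurable functions $g$ such that $\|g\|_Y=\|\jp y^{\sigma+2}g\|_\infty$ is finite. Let $\bar g$ denote the mean of $g$ with respect to $\rho\,dy$. If $\sigma>0$, set $P=0$. If $\sigma=0$, fix $\zeta_0\in C_c^\infty$ with mean $1$ and set $Pg=\zeta_0\bar g$. In both cases $L+P$ is injective on $H^1_\rho$, a space which contains $X$.

\begin{lemma}\label{lem:G}
There is a compact linear map $G:Y\to X$ such that $(L+P)Gg=g$.
\end{lemma}

\begin{proof}
For $0\le\lambda<1$ let $g_\lambda=e^{(1-\lambda^2)\Delta}g$, so that $g_0(0)=\bar g$. Suppose that $\sigma>0$, or that $\sigma=0$ and $\bar g=0$. By Mehler's formula, the equation $Lv=g$ is solved by
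\begin{equation}\label{mehler}
G_0g(y)=2\int_0^1\lambda^{\sigma-1}g_\lambda(\lambda y)\,d\lambda,
\end{equation}
and $G_0g$ has mean zero if $\sigma=0$. We take $G=G_0$ if $\sigma>0$, and $Gg=G_0(g-\zeta_0\bar g)+\bar g$ if $\sigma=0$. It remains to prove that $G_0$ is compact.

Let $\|g\|_Y\le1$. The heat kernel bounds give
\[
|g_\lambda(x)|+(1-\lambda)^{1/2}|\nabla g_\lambda(x)|\le C\jp x^{-\sigma-2}.
\]
Substitute $r=\lambda\jp y$ in \eqref{mehler}, and note that $\jp{\lambda y}^2\ge\jp r^2/2$. We obtain
\begin{align*}
\jp y^\sigma G_0g(y)&=2\int_0^{\jp y}r^{\sigma-1}g_\lambda(\lambda y)\,dr,\\
\jp y^{\sigma+1}\nabla G_0g(y)&=2\int_0^{\jp y}r^{\sigma}(\nabla g_\lambda)(\lambda y)\,dr .
\end{align*}
The first integrand is $O(r^{\sigma-1}\jp r^{-\sigma-2})$. When $\sigma=0$ it is moreover bounded for $r\le\frac12$, because $g_0(0)=0$ implies $|g_\lambda(\lambda y)|\le Cr$ there. The second integrand is $O(\jp r^{-2}(1-\lambda)^{-1/2})$.

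Thus $G_0$ is bounded with values in $X$. Moreover, the regions $r<\eta$, $r>1/\eta$ and $\lambda>1-\eta$ contribute an amount which tends to $0$ with $\eta$, uniformly in $y$ and $g$. Now let $g^j$ be bounded in $Y$ and converge weak-$*$ to $0$. On the remaining region we have $|\lambda y|\le1/\eta$ and $\lambda\le1-\eta$, so $g^j_\lambda(\lambda y)$ and $(\nabla g^j_\lambda)(\lambda y)$ tend to $0$ uniformly there. Hence $\|G_0g^j\|_X\to0$, which proves compactness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Loja}]
{\bf Step 1: analyticity.} We claim that $\calN:X\to Y$ and $E:X\to\R$ are real analytic near $W$.

For \eqref{HM}, $\gamma$ and $\Gamma$ extend to bounded holomorphic functions on a complex neighborhood of $N$, and $\calN$ is quadratic in the gradient. The claim follows. For \eqref{F} we have $\sigma p=\sigma+2$, so $\calN$ maps $X$ into $Y$, and both maps are polynomials if $p$ is odd.

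Suppose that $W\ge0$ and $W\not\equiv0$. Then $W=G(W^p)$. For $g=W^p$ we have $g_\lambda\geq0$ everywhere, and $g_\lambda(x)\ge c>0$ when $|x|\le1$ and $\lambda\le\frac12$. Restricting \eqref{mehler} to $\lambda\le1/(2\jp y)$ gives
\begin{equation}\label{lower}
W(y)\ge c\,\jp y^{-\sigma}.
\end{equation}
So $\varphi\mapsto\varphi/W$ is bounded from $X$ to $L^\infty$. The claim follows from the binomial series for $(1+\varphi/W)^p$ and $(1+\varphi/W)^{p+1}$.

{\bf Step 2: a coercive correction.} Let $B=\calN'(W)$. This is a differential operator of order at most one with bounded coefficients. Hence there is $C_4$ such that
\[
((L-B)\varphi,\varphi)\ge\tfrac12\|\nabla\varphi\|^2-C_4\|\varphi\|^2,\qquad\varphi\in H^1_\rho ,
\]
where the left-hand side is understood as a quadratic form. Let $(e_i)$ be an orthonormal basis of $L^2_\rho$ consisting of $C_c^\infty$ functions. Since the embedding $H^1_\rho\subset L^2_\rho$ is compact, for large $k$ we have
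\[
\|\varphi\|^2\le\frac{\|\varphi\|_{H^1_\rho}^2}{4(C_4+1)}+\sum_{i\le k}(\varphi,e_i)^2 .
\]
Put $\zeta_i=\sqrt{C_4+1}\,e_i$ and $\Pi\varphi=\sum_{i=1}^k(\varphi,\zeta_i)\zeta_i$. Then
\begin{equation}\label{coer}
((L-B+\Pi)\varphi,\varphi)\ge\tfrac14\|\varphi\|_{H^1_\rho}^2 .
\end{equation}

{\bf Step 3: the reduction.} For small $\xi\in\R^k$ we solve
\begin{equation}\label{red}
-\calM(v_\xi)+\Pi(v_\xi-W)=\sum_{i=1}^k\xi_i\zeta_i .
\end{equation}
For $\varphi=v_\xi-W\in X$, this equation is equivalent to
\[
\varphi-G\Big[\calN(W+\varphi)-\calN(W)+(P-\Pi)\varphi+\sum\xi_i\zeta_i\Big]=0 .
\]
The derivative of the left-hand side with respect to $\varphi$, at the origin, is $I-G(B+P-\Pi)$. It is a compact perturbation of the identity by Lemma~\ref{lem:G}. Its kernel consists of solutions of $(L-B+\Pi)\varphi=0$, and is trivial by \eqref{coer}. So it is invertible, and the analytic implicit function theorem gives an analytic map $\xi\mapsto v_\xi\in X$ with $v_0=W$.

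The function $\mathcal E(\xi)=E(v_\xi)$ is then analytic near $0\in\R^k$. By the gradient inequality of {\L}ojasiewicz \cite{Loj}, there is $\theta\in(0,\frac12)$ such that $|\mathcal E(\xi)-\mathcal E(0)|^{1-\theta}\le C|\nabla\mathcal E(\xi)|$ for small $\xi$. In view of \eqref{grad},
\begin{equation}\label{finite}
|E(v_\xi)-E(W)|^{1-\theta}\le C\|\calM(v_\xi)\| .
\end{equation}

{\bf Step 4: comparison.} Let $v$ be as in the statement. Set $\xi_i=(v-W,\zeta_i)$ and $\varphi=v-v_\xi$. Then $|\xi|+\|v_\xi-W\|_X\le C\eps_0$, and \eqref{red} gives
\[
\calM(v_\xi)=-\Pi\varphi,\qquad (L-B+\Pi)\varphi=-\calM(v)+\big(\calN(v)-\calN(v_\xi)-B\varphi\big).
\]
The expression $\calN(v)$ is a $C^1$ function of $(v,\nabla v)$, and these variables stay in a compact set. So the last bracket is pointwise at most $o(1)(|\varphi|+|\nabla\varphi|)$ as $\eps_0\to0$. Testing with $\varphi$ and using \eqref{coer}, we find for small $\eps_0$ that
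\begin{equation}\label{comp}
\|\varphi\|_{H^1_\rho}+\|\calM(v_\xi)\|\le C\|\calM(v)\| .
\end{equation}
Likewise, the density of $E$ is a $C^2$ function of $(v,\nabla v)$. Taylor's formula, \eqref{grad} and \eqref{comp} give
\[
|E(v)-E(v_\xi)|\le C\|\calM(v_\xi)\|\,\|\varphi\|+C\|\varphi\|_{H^1_\rho}^2\le C\|\calM(v)\|^2 .
\]
Together with \eqref{finite} and \eqref{comp}, this proves \eqref{LS} when $\|\calM(v)\|\le1$. When $\|\calM(v)\|>1$ the inequality holds because $E$ is bounded near $W$.
\end{proof}

\end{document}
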